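\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{examples}[lemma]{Examples}
\newtheorem{conjecture}[lemma]{Conjecture}

\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Projections over free products and separated graphs]
{Projections over free products and $C^*$-algebras of separated graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be unital $C^*$-algebras with a common unital subalgebra $D$. We show that
a summand of $A^k$ and a summand of $B^k$ have a complemented direct sum over the full free
product $A*_DB$ exactly when some hermitian form over $D$ is positive definite on the first
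and negative definite on the second.

From this we obtain a $C^*$-algebraic version of Bergman's coproduct theorem. If $D$ is an
AF algebra, the Murray--von Neumann monoid $\V(A*_DB)$ is the pushout of $\V(A)$ and $\V(B)$
over $\V(D)$. If $D$ only has real rank zero, the pushout still embeds, and we determine its
image.

It follows that the conjecture of Ara and Goodearl holds: the Leavitt path algebra and the
$C^*$-algebra of a finitely separated graph have the same monoid $\V$. In particular, every
conical commutative monoid is the Murray--von Neumann monoid of a $C^*$-algebra.
\end{abstract}

\maketitle

\section*{Introduction}

The isomorphism classes of finitely generated projective modules over a ring $A$ form a
commutative monoid $\V(A)$. This monoid is conical, that is, $x+y=0$ forces $x=y=0$. Bergman
\cite{B1} computed it for a coproduct of rings over a common semisimple subring. By the work
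of Bergman \cite{B2} and of Bergman and Dicks \cite{BD}, every conical commutative monoid
with an order-unit occurs for some algebra. When $A$ is a $C^*$-algebra, $\V(A)$ is the
monoid of Murray--von Neumann classes of projections. Bergman's arguments rest on leading
terms of finite sums of words, so they do not apply to completions.

Graph algebras are a class where the algebraic and analytic answers can be compared. Ara,
Moreno and Pardo \cite{AMP} proved that the Leavitt path algebra and the $C^*$-algebra of a
row-finite graph have the same monoid. Ara and Goodearl then introduced the Leavitt path
algebra $L(E,C)$ \cite{AG1} and the $C^*$-algebra $C^*(E,C)$ \cite{AG2} of a separated graph
(see \cite{Ara} for a recent survey). They computed $\V(L(E,C))$ and conjectured in
\cite[\S 7]{AG2} that the natural map $\V(L(E,C))\to\V(C^*(E,C))$ is an isomorphism for every
finitely separated graph. We prove this conjecture (Theorem \ref{graphs}), with no
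restriction on the cardinality of the graph.

The algebra $C^*(E,C)$ is built from full amalgamated free products, and the earlier results
closest to ours concern the group $K_0$ of such products. Thomsen \cite{Th} established a
six-term exact sequence for amalgamation over a finite-dimensional algebra, which was used in
\cite{AG2} to compute $K_0(C^*(E,C))$. R{\o}rdam and Villadsen \cite{RV} found the positive
cone of $K_0(\M_k(\C)*_\C\M_l(\C))$ when $k$ is a prime not dividing $l$, and obtained further
results on ordered $K_0$-groups of free products. Theorem \ref{main} describes the monoid
itself, for arbitrary factors:
\begin{center}
\emph{if $D$ is an AF algebra, then $\V(A*_DB)\cong\V(A)\oplus_{\V(D)}\V(B)$.}
\end{center}

Our argument has a parallel in the paper \cite{ARV} of Aranda Pino, Rangaswamy and Va\v{s}. They show
that the existence of orthogonal complements in the Leavitt path algebra of an acyclic graph
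is decided by the definiteness of hermitian forms over the base field. The forms are tested
in matrix algebras, and arbitrary graphs are reached through finite ones. Definite forms play a similar role here,
with the subalgebra $D$ in the place of the field. The form is now allowed to vary. The forms
that detect a given complement make up a convex set, and moving through this set produces
exactly the relations of the pushout.

Two further ingredients have precedents. The separation argument in Proposition \ref{form} is
a relative of the $S$-procedure of control theory \cite{MT} and of Vol\v{c}i\v{c}'s
certificates for stable pencils \cite{Vo}. Lemma \ref{linear} is Higman's linearization trick
\cite{Hi}, in a form close to Waldhausen's Mayer--Vietoris presentations \cite{Wa}.

In \S 1 we fix notation and collect facts on projective modules, free products and separated
graphs. In \S 2 we construct the forms (Proposition \ref{form}) and extract an invariant from
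them (Proposition \ref{constant}). The free product theorem is proved in \S 3, where we also
deduce that finitely generated projective modules over the full $C^*$-algebra of a free group
are free. In \S 4 we prove the Ara--Goodearl conjecture and realize all conical monoids.

\section{Definitions and preliminaries}

We write $\N=\{0,1,2,\dots\}$. For a $C^*$-algebra $A$, the monoid $\V(A)$ consists of the
Murray--von Neumann classes of projections in $\bigcup_n\M_n(A)$, added by orthogonal sum. The
functors $\V$ and $K_0$ commute with inductive limits of $C^*$-algebras.

Let $A$ be unital. We identify $\V(A)$ with the monoid of isomorphism classes of finitely
generated projective right $A$-modules. \emph{All modules below are of this kind.} We realize
each of them as $pA^n$ for a projection $p$, so that module maps are matrices and have norms
and adjoints. For a self-adjoint endomorphism $h$ of a module, $h>0$ means that $h\geq c1$ for
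some real $c>0$, and $h<0$ means $-h>0$. Both conditions hold on the zero module. A module map
is called \emph{split} if it has a left inverse.

\begin{lemma}\label{split}
Let $T\colon P\to Q$ be a map of modules over a unital $C^*$-algebra.
\begin{enumerate}[{\rm (i)}]
\item $T$ is split if and only if $T^*T>0$.
\item The split maps $P\to Q$ form an open set, on which the isomorphism class of the cokernel
is locally constant.
\item If $T=(T_1,T_2)\colon P\to Q_1\oplus Q_2$ and $T_1$ is split, then $T$ is split and
$\coker T\cong\coker T_1\oplus Q_2$.
\item If $T\colon P_1\oplus P_2\to Q$ is split, then so is $T|_{P_1}$, and
$\coker(T|_{P_1})\cong\coker T\oplus P_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $ST=1$, then $1\leq\|S\|^2T^*T$. If $T^*T>0$, then $(T^*T)^{-1}T^*$ is a left inverse. This
gives (i) and the openness in (ii). The cokernel of a split map $T$ is isomorphic to the range
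of the projection $1-T(T^*T)^{-1}T^*$, which depends continuously on $T$. Projections at
distance less than $1$ are equivalent, so (ii) follows. For (iii), apply (ii) to the path
$(T_1,tT_2)$, $0\leq t\leq1$. For (iv), write $Q=TP_1\oplus TP_2\oplus Q'$.
\end{proof}

Throughout \S\S 1--3, $A$ and $B$ are unital $C^*$-algebras and $D$ is a $C^*$-algebra
unitally embedded in both. We put
$$R=A*_DB,$$
the \emph{full amalgamated free product}. It is the universal $C^*$-algebra generated by
unital $^*$-homomorphic images of $A$ and $B$ that agree on $D$. Representations of these
algebras are taken to be unital. The next lemma is a standard dilation argument, and its last
assertion is due to Blackadar \cite{Bl}.

\begin{lemma}\label{glue}
Let $H_A$ and $H_B$ be representations of $A$ and $B$ whose restrictions to $D$ have a common
subrepresentation $H_0$. Then some representation of $R$ contains $H_A$ as an
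$A$-subrepresentation and $H_B$ as a $B$-subrepresentation, with the two copies of $H_0$
identified. In particular, $A$ and $B$ embed in $R$.
\end{lemma}
\begin{proof}
Since states extend, every representation of $D$ is a direct summand of the restriction of a
representation of $A$, and likewise for $B$. Write $H_A=H_0\oplus K_1$ and $H_B=H_0\oplus L_1$
over $D$. Choose successively representations $K_2,K_3,\dots$ of $D$ such that
$K_i\oplus K_{i+1}$ extends to $B$ for odd $i$ and to $A$ for even $i$. Choose $L_2,L_3,\dots$
in the same way with $A$ and $B$ interchanged. On $H_0\oplus\bigoplus_iK_i\oplus\bigoplus_iL_i$,
let $A$ act through the blocks
$$H_0\oplus K_1,\qquad K_{2i}\oplus K_{2i+1},\qquad L_{2i-1}\oplus L_{2i}\qquad(i\geq1),$$
and let $B$ act through the blocks $H_0\oplus L_1$, $L_{2i}\oplus L_{2i+1}$ and
$K_{2i-1}\oplus K_{2i}$. The two actions agree on $D$. For the last assertion take $H_A$ and
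$H_B$ faithful and $H_0=0$.
\end{proof}

If $P$ is a module over $A$ or over $B$, then $P_R$ denotes the $R$-module obtained by
extending scalars. We use the same letter for a map and for its extension. By Lemmas
\ref{split}(i) and \ref{glue}, a map is split if and only if its extension is. Let
$$\mathcal M=\V(A)\oplus_{\V(D)}\V(B)$$
be the pushout of commutative monoids. It is the quotient of $\V(A)\oplus\V(B)$ by the
congruence generated by $([r],0)\sim(0,[r])$, where $r$ runs over the projections in matrix
algebras over $D$. Extension of scalars defines a homomorphism
$$\Gamma\colon\mathcal M\to\V(R).$$

The algebra $D$ has \emph{real rank zero} if its invertible self-adjoint elements are dense
among its self-adjoint elements. In that case, for every $k$, both the invertible self-adjoint
elements and the self-adjoint elements of finite spectrum are dense in the self-adjoint part
of $\M_k(D)$ \cite{BP}. An \emph{AF algebra} is the closure of a directed union of
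finite-dimensional $C^*$-subalgebras. Such an algebra has real rank zero.

We turn to graphs. Let $E=(E^0,E^1,r,s)$ be a directed graph of any cardinality. A
\emph{finitely separated graph} is a pair $(E,C)$, where $C=\bigsqcup_{v\in E^0}C_v$ and each
$C_v$ is a partition of $s^{-1}(v)$ into nonempty finite sets. The \emph{Leavitt path algebra}
$L(E,C)$ is the complex $^*$-algebra with generators $E^0\cup E^1$ and the following
relations:
\begin{enumerate}
\item[(V)] $v^*=v$ and $vw=\delta_{v,w}v$ for $v,w\in E^0$;
\item[(E)] $s(e)e=er(e)=e$ for $e\in E^1$;
\item[(S1)] $e^*f=\delta_{e,f}\,r(e)$ for $e,f\in Z$ and $Z\in C$;
\item[(S2)] $v=\sum_{e\in Z}ee^*$ for $v\in E^0$ and $Z\in C_v$.
\end{enumerate}
The universal $C^*$-algebra with this presentation is $C^*(E,C)$. The \emph{graph monoid}
$M(E,C)$ is the commutative monoid with generators $a_v$, $v\in E^0$, and relations
$$a_v=\sum_{e\in Z}a_{r(e)}\qquad(v\in E^0,\ Z\in C_v).$$
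The assignment $a_v\mapsto[v]$ is an isomorphism $M(E,C)\to\V(L(E,C))$ by
\cite[Theorem 4.3]{AG1}.

\begin{examples}\label{examples}
{\rm (i) Let $E$ be row-finite, and let $C_v=\{s^{-1}(v)\}$ whenever $v$ is not a sink. Then
$C^*(E,C)$ is the usual graph algebra $C^*(E)$. Its vertex projections are nonzero, and
$a_v\mapsto[v]$ is an isomorphism $M(E,C)\to\V(C^*(E))$ by \cite[Theorems 3.5 and 7.1]{AMP}.

(ii) Let $E$ have two vertices $v,w$ and $m+n$ edges from $v$ to $w$, separated into a set of
$m$ edges and a set of $n$ edges. The full corner $wC^*(E,C)w$ is McClanahan's algebra
$U^{\rm nc}_{m,n}$, the universal $C^*$-algebra generated by the entries of a unitary
$m\times n$ matrix (see \cite{AG2,Mc}).}
\end{examples}

\section{Definite forms over the common subalgebra}

A \emph{pair} $\sigma=(\alpha,\beta)$ of size $k\geq1$ consists of an $A$-module map
$\alpha\colon X\to A^k$ and a $B$-module map $\beta\colon Y\to B^k$. It determines the map
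$$T_\sigma\colon X_R\oplus Y_R\to R^k,\qquad T_\sigma(x,y)=\alpha x+\beta y.$$
We call $\sigma$ \emph{split} if $T_\sigma$ is split, and then we put
$\coker\sigma=\coker T_\sigma$.

A \emph{separating form} for $\sigma$ is a self-adjoint matrix $g\in\M_k(D)$ such that
$$\alpha^*g\alpha>0\qquad\text{and}\qquad\beta^*g\beta<0.$$
The set $G(\sigma)$ of separating forms is convex and open in the self-adjoint part of
$\M_k(D)$. The first inequality involves only $A$ and the second only $B$, yet together they
decide whether $\sigma$ is split over $R$.

\begin{proposition}\label{form}
A pair is split if and only if it has a separating form.
\end{proposition}
\begin{proof}
Let $g\in G(\sigma)$. Put $T=T_\sigma$ and $S=T_{(\alpha,-\beta)}$. The real part of $S^*gT$ is
$$\begin{pmatrix}\alpha^*g\alpha&0\\0&-\beta^*g\beta\end{pmatrix}>0.$$
Hence $S^*gT$ is invertible and $T$ is split.

Conversely, let $\sigma$ be split. Then $\alpha$ and $\beta$ are split. If $X=0$ we may take
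$g=-1$, and if $Y=0$ we may take $g=1$. Otherwise let $e\in\M_k(A)$ and $f\in\M_k(B)$ be the
nonzero projections onto the ranges of $\alpha$ and $\beta$, and put
\begin{align*}
\Sigma_A&=\{\varphi|_{\M_k(D)}:\varphi\text{ is a state of }\M_k(A),\ \varphi(e)=1\},\\
\Sigma_B&=\{\psi|_{\M_k(D)}:\psi\text{ is a state of }\M_k(B),\ \psi(f)=1\}.
\end{align*}
These are nonempty, convex, weak$^*$ compact sets of states of $\M_k(D)$.

We claim that they are disjoint. Suppose that $\varphi$ and $\psi$ as above agree on
$\M_k(D)$. By the GNS construction they are the vector states of unit vectors
$\xi=(\xi_i)\in H_A^k$ and $\zeta=(\zeta_i)\in H_B^k$, for representations $H_A$ of $A$ and
$H_B$ of $B$. We have $e\xi=\xi$, $f\zeta=\zeta$ and
$$\langle d\xi_j,\xi_i\rangle=\langle d\zeta_j,\zeta_i\rangle
\qquad(d\in D,\ 1\leq i,j\leq k).$$
So $\sum d_i\xi_i\mapsto\sum d_i\zeta_i$ extends to a unitary equivalence between the
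$D$-subrepresentations generated by the $\xi_i$ and by the $\zeta_i$. Lemma \ref{glue} gives a
representation $H$ of $R$ in which $\xi=\zeta$. This unit vector of $H^k$ lies in the ranges
of both $\alpha$ and $\beta$. That is impossible, because $T_\sigma$ has a left inverse and
therefore acts injectively in every representation. The claim is proved.

By the Hahn--Banach theorem, some self-adjoint $g\in\M_k(D)$ strictly separates $\Sigma_A$
from $\Sigma_B$. After adding a real multiple of $1$ to $g$, we obtain $c>0$ such that all
states in $\Sigma_A$ are at least $c$ on $g$ and all states in $\Sigma_B$ are at most $-c$ on
$g$. Every state $\omega$ of $e\M_k(A)e$ gives a state $\varphi(x)=\omega(exe)$ with
$\varphi(e)=1$. Hence $ege\geq ce$, and similarly $fgf\leq-cf$. Thus
$\alpha^*g\alpha\geq c\,\alpha^*\alpha>0$ and $\beta^*g\beta\leq-c\,\beta^*\beta<0$.
\end{proof}

We now use a separating form to compute the cokernel. Fix a split pair
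$\sigma=(\alpha,\beta)$ of size $k$. For a projection $p\in\M_k(D)$ define
\begin{align*}
a(p)&=[\coker(p\alpha\colon X\to pA^k)]\in\V(A)&&\text{if }\alpha^*p\alpha>0,\\
b(p)&=[\coker(p\beta\colon Y\to pB^k)]\in\V(B)&&\text{if }\beta^*p\beta>0.
\end{align*}

\begin{lemma}\label{ab}
The function $a$ has the following properties, and so does $b$ with $\beta$ in place of
$\alpha$.
\begin{enumerate}[{\rm (i)}]
\item If $a(p)$ is defined and $q\in\M_k(D)$ is a projection orthogonal to $p$, then
$a(p+q)=a(p)+[q]$.
\item For every $c>0$ there is $\varepsilon>0$ such that, whenever $p,p'$ are projections with
$\alpha^*p\alpha\geq c1$ and $\|p-p'\|<\varepsilon$, the class $a(p')$ is defined and equals
$a(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Lemma \ref{split}(iii). For (ii), note that $a(p)$ is the class of the projection
$p-p\alpha(\alpha^*p\alpha)^{-1}\alpha^*p$. This expression is uniformly continuous on the set
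of projections $p$ with $\alpha^*p\alpha\geq(c/2)1$, and that set contains $p'$ when
$\varepsilon$ is small.
\end{proof}

Let $g\in G(\sigma)$ be invertible, and let $p_g\in\M_k(D)$ be its spectral projection for
$(0,\infty)$. Since $-\|g\|(1-p_g)\leq g\leq\|g\|p_g$, both $a(p_g)$ and $b(1-p_g)$ are
defined. We put
$$\nu(\sigma,g)=a(p_g)+b(1-p_g)\in\mathcal M.$$

\begin{lemma}\label{cokernel}
If $g\in G(\sigma)$ is invertible, then $\Gamma(\nu(\sigma,g))=[\coker\sigma]$.
\end{lemma}
\begin{proof}
Write $p=p_g$, and let $g=g_+-g_-$ be the decomposition into positive and negative parts. For
$0\leq t\leq1$ put
$$\alpha_t=\big(p+t(1-p)\big)\alpha,\qquad\beta_t=\big(tp+(1-p)\big)\beta.$$
Then
$$\alpha_t^*g\alpha_t=\alpha^*(g_+-t^2g_-)\alpha\geq\alpha^*g\alpha,\qquad
\beta_t^*g\beta_t=\beta^*(t^2g_+-g_-)\beta\leq\beta^*g\beta.$$
By Proposition \ref{form} all the pairs $(\alpha_t,\beta_t)$ are split, and by Lemma
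\ref{split}(ii) their cokernels are isomorphic. For $t=1$ the pair is $\sigma$. For $t=0$ its
map is the direct sum of $p\alpha\colon X_R\to pR^k$ and
$(1-p)\beta\colon Y_R\to(1-p)R^k$, whose cokernel has class $\Gamma(a(p)+b(1-p))$.
\end{proof}

As $g$ moves in $G(\sigma)$, part of its spectrum may cross $0$. The next proof shows that
such a crossing only transfers a projection over $D$ from one summand of $\nu(\sigma,g)$ to
the other. No cancellation in $\mathcal M$ is used.

\begin{proposition}\label{constant}
Let $D$ have real rank zero and let $\sigma$ be a split pair. Then $G(\sigma)$ contains
invertible elements $g$, and $\nu(\sigma,g)$ is the same for all of them.
\end{proposition}
\begin{proof}
The set $G(\sigma)$ is nonempty, open and convex, and its invertible elements are dense in it.
We show that every $g_0\in G(\sigma)$ has a neighborhood on whose invertible elements
$\nu(\sigma,\cdot)$ is constant. Assigning that constant to $g_0$ then defines a locally
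constant function on the connected set $G(\sigma)$, which proves the proposition.

Put $m=\|g_0\|+1$. Choose $\eta,c>0$ and $0<\delta_0<1$ such that every self-adjoint
$h\in\M_k(D)$ with $\|h-g_0\|<\delta_0$ satisfies
$$\alpha^*(h-\eta)\alpha\geq c1,\qquad\beta^*(h+\eta)\beta\leq-c1.$$
Let $\varepsilon$ be given by Lemma \ref{ab}(ii), for both $a$ and $b$, for the constant
$c/m$.

Let $0<\delta<\delta_0$, and take a self-adjoint $h$ of finite spectrum with
$\|h-g_0\|<\delta$. Let $r_+,r_0,r_-\in\M_k(D)$ be its spectral projections for
$(\eta,\infty)$, $[-\eta,\eta]$ and $(-\infty,-\eta)$. From $h-\eta\leq mr_+$ and
$h+\eta\geq-mr_-$ we get
\begin{equation}\label{lower}
\alpha^*r_+\alpha\geq(c/m)1,\qquad\beta^*r_-\beta\geq(c/m)1.
\end{equation}

Now let $g$ be any invertible self-adjoint element with $\|g-g_0\|<\delta$, and write $p=p_g$.
Fix a continuous function $\chi\colon\mathbb R\to[0,1]$ that is $0$ on $(-\infty,0]$ and $1$
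on $[\eta,\infty)$. Then
$$(1-p)r_+=(1-p)\big(\chi(h)-\chi(g)\big)r_+,\qquad
pr_-=p\big(\chi(-h)-\chi(-g)\big)r_-.$$
The functional calculus is continuous at $g_0$, so both elements tend to $0$ as $\delta\to0$,
uniformly in $h$ and $g$. Since $r_++r_0+r_-=1$, the same is true of $p-(r_++r_0pr_0)$, and
hence of $(r_0pr_0)^2-r_0pr_0$. Applying functional calculus to $r_0pr_0$, we see that
$\delta$ can be fixed so small that, for all such $h$ and $g$, there is a projection
$q\leq r_0$ in $\M_k(D)$ with
$$\|p-(r_++q)\|<\varepsilon.$$
Then also $\|(1-p)-(r_-+r_0-q)\|<\varepsilon$. By \eqref{lower} and Lemma \ref{ab},
$$a(p)=a(r_+)+[q],\qquad b(1-p)=b(r_-)+[r_0-q].$$
The projections $q$ and $r_0-q$ have entries in $D$, so in $\mathcal M$ we obtain
$$\nu(\sigma,g)=a(r_+)+b(r_-)+[r_0].$$
With $h$ kept fixed, the right-hand side does not depend on $g$.
\end{proof}

When $D$ has real rank zero we denote this common value by $\nu(\sigma)$.

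Let $P$ be an $A$-module and $Q$ a $B$-module. We say that a pair $\sigma'=(\alpha',\beta')$
\emph{extends $\sigma$ by $(P,Q)$} if $\alpha'\colon X\oplus P\to A^k$ and
$\beta'\colon Y\oplus Q\to B^k$ restrict to $\alpha$ on $X$ and to $\beta$ on $Y$.

\begin{lemma}\label{additive}
Let $D$ have real rank zero, and let $\sigma'$ be a split pair that extends $\sigma$ by
$(P,Q)$. Then $\nu(\sigma)=\nu(\sigma')+[P]+[Q]$. If moreover $\coker\sigma'=0$, then
$\nu(\sigma)=[P]+[Q]$.
\end{lemma}
\begin{proof}
Take an invertible $g\in G(\sigma')$. It also belongs to $G(\sigma)$. Lemma \ref{split}(iv),
applied to $p_g\alpha'$ and to $(1-p_g)\beta'$, gives
$\nu(\sigma,g)=\nu(\sigma',g)+[P]+[Q]$.

Suppose that $\coker\sigma'=0$. By Lemma \ref{cokernel}, the two projections that define
$\nu(\sigma',g)$ become zero over $R$. Since $A$ and $B$ embed in $R$, they are zero. Thus
$\nu(\sigma')=0$.
\end{proof}

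\section{Projections over amalgamated free products}

Call an $R$-module \emph{induced} if it is isomorphic to $P_R\oplus Q_R$ for an $A$-module $P$
and a $B$-module $Q$. The image of $\Gamma$ consists of the classes of induced modules. To
apply \S 2, we have to replace arbitrary maps between induced modules by pairs.

\begin{lemma}\label{linear}
Let $N$ be an induced module. For $i=1,\dots,l$, let $P_i$ be an $A$-module, $Q_i$ a
$B$-module, and $\theta_i\colon(P_i)_R\oplus(Q_i)_R\to N$ a split map. Then there are split
pairs $\sigma,\sigma_1,\dots,\sigma_l$ such that $\sigma_i$ extends $\sigma$ by $(P_i,Q_i)$
and $\coker\sigma_i\cong\coker\theta_i$ for every $i$.
\end{lemma}
\begin{proof}
By a \emph{presentation} of $N$ we mean a split pair $\sigma$, of some size $k$, together with
a surjection $\pi\colon R^k\to N$ whose kernel is the range of $T_\sigma$. Its
\emph{generators} are the images $\pi(\epsilon_1),\dots,\pi(\epsilon_k)$ of the standard basis
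vectors.

A presentation exists. Indeed, if $N\cong P_R\oplus Q_R$, write $P\oplus X=A^m$ and
$Q\oplus Y=B^n$. Take $k=m+n$, and let $\alpha$ and $\beta$ be the inclusions of $X$ into the
first $m$ coordinates and of $Y$ into the last $n$.

Given a presentation and a vector $x\in A^k$, define a pair $\tilde\sigma$ of size $k+1$ and a
map $\tilde\pi\colon R^k\oplus R\to N$ by
$$\tilde\alpha(z,t)=(\alpha z-xt,\,t),\qquad\tilde\beta(y)=(\beta y,\,0),\qquad
\tilde\pi(w,t)=\pi(w+xt),$$
where $\tilde\alpha$ has domain $X\oplus A$. The automorphism $(w,t)\mapsto(w+xt,t)$ of
$R^{k+1}$ turns $T_{\tilde\sigma}$ into $T_\sigma\oplus1_R$ and $\tilde\pi$ into
$(w,t)\mapsto\pi(w)$. So we again have a presentation, and its generators are the old ones
together with $\pi(x)$. The same can be done for $x\in B^k$.

In particular, we may adjoin to the generators a sum of two of them, or the product of one of
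them with an element of $A\cup B$. Let $R_0$ be the subalgebra of $R$ generated by $A\cup B$.
Repeating these steps, we can adjoin any finite subset of $\pi(R_0^k)$, and $\pi(R_0^k)$ is
dense in $N$. Thus any finitely many elements of $N$ can be approximated arbitrarily well by
generators of a single presentation.

Now let $P=pA^m$. A map $\theta\colon P_R\to N$ has the form $\theta(x)=\sum_jn_jx_j$, where
$n_j=\theta(p\epsilon_j)$. If each $n_j$ is close to a generator $\pi(\epsilon_{i(j)})$, then
$\theta$ is close to $\pi\gamma$, where $\gamma\colon P\to A^k$ is the $A$-module map
$\gamma(x)=\sum_j\epsilon_{i(j)}x_j$. The same holds for $B$-modules. Hence there are a single
presentation $(\sigma,\pi)$ and maps $\gamma_i\colon P_i\to A^k$ and
$\gamma_i'\colon Q_i\to B^k$ such that each map
$$\theta_i'(x,y)=\pi(\gamma_ix+\gamma_i'y)$$
is as close to $\theta_i$ as we wish. By Lemma \ref{split}(ii), we may assume that $\theta_i'$
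is split and that $\coker\theta_i'\cong\coker\theta_i$.

Let $\sigma_i$ be the extension of $\sigma$ given by $\gamma_i$ and $\gamma_i'$. The maps
$T_\sigma$ and $\theta_i'$ are injective and $\pi T_\sigma=0$, so $T_{\sigma_i}$ is injective.
Its cokernel is isomorphic, through $\pi$, to the projective module $\coker\theta_i'$.
Therefore $\sigma_i$ is split and has the required cokernel.
\end{proof}

We can now prove the free product theorem.

\begin{theorem}\label{main}
Let $A$ and $B$ be unital $C^*$-algebras with a common unital $C^*$-subalgebra $D$ of real
rank zero, and let
$$\Gamma\colon\V(A)\oplus_{\V(D)}\V(B)\to\V(A*_DB)$$
be the natural homomorphism.
\begin{enumerate}[{\rm (i)}]
\item $\Gamma$ is injective.
\item An element of $\V(A*_DB)$ belongs to the image of $\Gamma$ if and only if its class in
$K_0(A*_DB)$ belongs to the image of $K_0(A)\oplus K_0(B)$.
\item If $D$ is an AF algebra, in particular if $D$ is finite-dimensional, then $\Gamma$ is an
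isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Suppose that $\Gamma([P_1]+[Q_1])=\Gamma([P_2]+[Q_2])$. Then there are an induced module
$N$ and isomorphisms $\theta_i\colon(P_i)_R\oplus(Q_i)_R\to N$ for $i=1,2$. Lemma \ref{linear}
gives a split pair $\sigma$ and split extensions $\sigma_i$ of $\sigma$ by $(P_i,Q_i)$ with
$\coker\sigma_i=0$. By Lemma \ref{additive},
$$[P_1]+[Q_1]=\nu(\sigma)=[P_2]+[Q_2]\quad\text{in }\mathcal M.$$

(ii) The condition is clearly necessary. Let $W$ be an $R$-module that satisfies it. Then its
class in $K_0(R)$ is a difference of classes of induced modules. Free modules are induced, so
$W\oplus P_R\oplus Q_R\cong N$ for some $P$, $Q$ and some induced $N$. Thus $W$ is the
cokernel of a split map $P_R\oplus Q_R\to N$. By Lemma \ref{linear}, $W\cong\coker\sigma_1$
for a split pair $\sigma_1$. Lemma \ref{cokernel} gives $[W]=\Gamma(\nu(\sigma_1))$.

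(iii) By (i) and (ii), it is enough to see that $K_0(A)\oplus K_0(B)\to K_0(R)$ is onto. If
$A$ and $B$ are separable and $D$ is finite-dimensional, Thomsen's six-term sequence \cite{Th}
contains the exact sequence
$$K_0(A)\oplus K_0(B)\longrightarrow K_0(A*_DB)\longrightarrow K_1(D),$$
and $K_1(D)=0$. In general, the universal property shows that $R$ is the inductive limit of
the algebras $A'*_{D'}B'$. Here $D'$ runs through a directed family of finite-dimensional
unital subalgebras with dense union in $D$, and $A'\subseteq A$ and $B'\subseteq B$ are
separable $C^*$-subalgebras containing $D'$. Continuity of $K_0$ completes the proof.
\end{proof}

The theorem fails without a hypothesis on $D$. Embed $D=C[0,1]$ by restriction in
$$A=C[0,\tfrac13]\oplus C[\tfrac13,1]\qquad\text{and}\qquad
B=C[0,\tfrac23]\oplus C[\tfrac23,1].$$
Let $p\in A$ and $q\in B$ be the units of the first summands. If $d\in D$ is $1$ on
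$[0,\frac13]$ and $0$ on $[\frac23,1]$, then $p=pd$ and $d=dq$, so $p\leq q$ in $R$. Hence $R$
is commutative, its spectrum is a disjoint union of three intervals, and $\V(R)=\N^3$. The
image of $\Gamma$ is generated by $(1,0,0)$, $(0,1,1)$, $(1,1,0)$ and $(0,0,1)$. It omits
$[q-p]=(0,1,0)$, although this element satisfies the condition in (ii).

The first part of the next corollary extends the computation of \cite{RV} to all $k$ and $l$.

\begin{corollary}\label{free}
\begin{enumerate}[{\rm (i)}]
\item If $D$ is an AF algebra, the positive cone of $K_0(A*_DB)$ is the sum of the images of
the positive cones of $K_0(A)$ and $K_0(B)$. For all $k,l\geq1$,
$$\V(\M_k(\C)*_\C\M_l(\C))\cong\langle x,y\mid kx=ly\rangle.$$
\item Every finitely generated projective module over the full $C^*$-algebra of a free group
is free.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) is immediate from Theorem \ref{main}(iii). For (ii), recall that
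$\V(C(\mathbb T))=\N\cdot[1]$ and that $C^*(F_{n+1})=C^*(F_n)*_\C C(\mathbb T)$. By induction,
$\V(C^*(F_n))=\N\cdot[1]$ for all finite $n$. Free groups of infinite rank are covered by
taking inductive limits.
\end{proof}

\section{The Ara--Goodearl Conjecture for separated graphs}

We come to the problem stated in the Introduction.

\begin{conjecture}
{\rm (Ara and Goodearl, \cite[\S 7]{AG2})}. For every finitely separated graph $(E,C)$, the
natural map $M(E,C)\to\V(C^*(E,C))$ is an isomorphism.
\end{conjecture}

As in \cite{ARV}, we treat finite graphs first and then pass to a direct limit.

\begin{theorem}\label{graphs}
Let $(E,C)$ be a finitely separated graph of arbitrary cardinality. Then $a_v\mapsto[v]$
defines an isomorphism $M(E,C)\to\V(C^*(E,C))$. Consequently, the natural map
$\V(L(E,C))\to\V(C^*(E,C))$ is an isomorphism.
\end{theorem}
\begin{proof}
Suppose first that $E$ is finite, and put $D=\C^{E^0}$, so that $\V(D)$ is the free
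commutative monoid on $E^0$. We use induction on $|C|$. The case $|C|\leq1$ is contained in
Examples \ref{examples}(i).

If $|C|>1$, write $C=C'\sqcup C''$ with both parts nonempty. Let $E'$ and $E''$ have vertex
set $E^0$ and edge sets $\bigcup C'$ and $\bigcup C''$. Put $A=C^*(E',C')$ and
$B=C^*(E'',C'')$. By induction, $\V(A)=M(E',C')$ and $\V(B)=M(E'',C'')$. Both sides of each
defining relation of these monoids are nonempty sums, so no $a_v$ is zero. Hence $D$ embeds
unitally in $A$ and in $B$. Comparing presentations gives $C^*(E,C)=A*_DB$, and Theorem
\ref{main} gives
$$\V(C^*(E,C))\cong M(E',C')\oplus_{\V(D)}M(E'',C'').$$
This pushout has generators $a_v$, subject to the relations from $C'$ together with those from
$C''$. So it is $M(E,C)$, and the isomorphism sends $a_v$ to $[v]$.

Now let $E$ be arbitrary. Consider the finite separated graphs $(F,C')$ in which $C'$ is a
finite subset of $C$, $F^1=\bigcup C'$, and $F^0$ is a finite subset of $E^0$ containing the
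sources and ranges of these edges. They form a directed set under inclusion. The presentations
of $C^*(E,C)$ and of $M(E,C)$ are the directed unions of the corresponding presentations for
these graphs. Therefore
$$C^*(E,C)=\varinjlim C^*(F,C'),\qquad M(E,C)=\varinjlim M(F,C').$$
The maps $a_v\mapsto[v]$ are compatible with both systems, so continuity of $\V$ gives the
first assertion. The second follows from $M(E,C)\cong\V(L(E,C))$.
\end{proof}

Ara and Goodearl observed that their conjecture would determine the range of $\V$ on
$C^*$-algebras. We include the short deduction.

\begin{corollary}\label{realize}
A commutative monoid $M$ is isomorphic to $\V(A)$ for some $C^*$-algebra $A$ if and only if it
is conical. If $M$ is countable, $A$ can be chosen separable. If $u$ is a nonzero order-unit
of $M$, then $A$ can also be chosen unital, with $[1]$ corresponding to $u$.
\end{corollary}
\begin{proof}
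Every $\V(A)$ is conical. Conversely, let $M$ be conical and put $E^0=M\setminus\{0\}$. For
each $(x,y)\in E^0\times E^0$, the sum $x+y$ is again a vertex. Introduce two edges with
source $x+y$ and ranges $x$ and $y$, and let them form one member of $C$. Then $M(E,C)$ has
generators $a_x$ and relations $a_{x+y}=a_x+a_y$, so it is isomorphic to $M$. By Theorem
\ref{graphs} we may take $A=C^*(E,C)$, which is separable when $M$ is countable.

If $u$ is an order-unit, every vertex projection is equivalent to a subprojection of a finite
direct sum of copies of the vertex projection $u$. So $uAu$ is a full corner of $A$, and its
inclusion induces an isomorphism $\V(uAu)\cong\V(A)$.
\end{proof}

Theorem \ref{graphs} also applies to the algebras of Examples \ref{examples}(ii). It gives
$$\V(U^{\rm nc}_{m,n})\cong\langle x\mid mx=nx\rangle,\qquad x=[1].$$
If $m,n\geq2$, then $x$ is not a sum of two nonzero elements. Hence $0$ and $1$ are the only
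projections in $U^{\rm nc}_{m,n}$, even though for $m\neq n$ this algebra has isomorphic free
modules of different ranks.

\begin{thebibliography}{99}

\bibitem{B1} \textsc{G. M. Bergman}, Modules over coproducts of rings, \emph{Trans. Amer.
Math. Soc.} \textbf{200} (1974), 1--32.

\bibitem{B2} \textsc{G. M. Bergman}, Coproducts and some universal ring constructions,
\emph{Trans. Amer. Math. Soc.} \textbf{200} (1974), 33--88.

\bibitem{BD} \textsc{G. M. Bergman, W. Dicks}, Universal derivations and universal ring
constructions, \emph{Pacific J. Math.} \textbf{79} (1978), 293--337.

\bibitem{AMP} \textsc{P. Ara, M. A. Moreno, E. Pardo}, Nonstable $K$-theory for graph
algebras, \emph{Algebr. Represent. Theory} \textbf{10} (2007), 157--178.

\bibitem{AG1} \textsc{P. Ara, K. R. Goodearl}, Leavitt path algebras of separated graphs,
\emph{J. Reine Angew. Math.} \textbf{669} (2012), 165--224.

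\bibitem{AG2} \textsc{P. Ara, K. R. Goodearl}, $C^*$-algebras of separated graphs,
\emph{J. Funct. Anal.} \textbf{261} (2011), 2540--2568.

\bibitem{Ara} \textsc{P. Ara}, An introduction to separated graphs and their type semigroups,
arXiv:2604.18304 (2026).

\bibitem{Th} \textsc{K. Thomsen}, On the $KK$-theory and the $E$-theory of amalgamated free
products of $C^*$-algebras, \emph{J. Funct. Anal.} \textbf{201} (2003), 30--56.

\bibitem{RV} \textsc{M. R{\o}rdam, J. Villadsen}, On the ordered $K_0$-group of universal free
product $C^*$-algebras, \emph{$K$-Theory} \textbf{15} (1998), 307--322.

\bibitem{ARV} \textsc{G. Aranda Pino, K. M. Rangaswamy, L. Va\v{s}}, $^*$-Regular Leavitt path
algebras of arbitrary graphs, \emph{Acta Math. Sin. (Engl. Ser.)} \textbf{28} (2012),
957--968.

\bibitem{MT} \textsc{A. Megretski, S. Treil}, Power distribution inequalities in optimization
and robustness of uncertain systems, \emph{J. Math. Systems Estim. Control} \textbf{3} (1993),
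301--319.

\bibitem{Vo} \textsc{J. Vol\v{c}i\v{c}}, Stable noncommutative polynomials and their
determinantal representations, \emph{SIAM J. Appl. Algebra Geom.} \textbf{3} (2019), 152--171.

\bibitem{Hi} \textsc{G. Higman}, The units of group-rings, \emph{Proc. London Math. Soc. (2)}
\textbf{46} (1940), 231--248.

\bibitem{Wa} \textsc{F. Waldhausen}, Algebraic $K$-theory of generalized free products,
\emph{Ann. of Math. (2)} \textbf{108} (1978), 135--256.

\bibitem{Bl} \textsc{B. Blackadar}, Weak expectations and nuclear $C^*$-algebras,
\emph{Indiana Univ. Math. J.} \textbf{27} (1978), 1021--1026.

\bibitem{BP} \textsc{L. G. Brown, G. K. Pedersen}, $C^*$-algebras of real rank zero,
\emph{J. Funct. Anal.} \textbf{99} (1991), 131--149.

\bibitem{Mc} \textsc{K. McClanahan}, $K$-theory and Ext-theory for rectangular unitary
$C^*$-algebras, \emph{Rocky Mountain J. Math.} \textbf{23} (1993), 1063--1080.

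\end{thebibliography}
\end{document}
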